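\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dev}{dev}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Density of divisible convex sets]{Density of divisible convex sets and non-hyperbolic Hilbert geometries of finite volume}
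\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every properly convex domain in $\R P^n$ is a limit of strictly convex divisible domains. It is also a limit of strictly convex domains with a non-compact finite volume quotient by a subgroup of $\SL(n+1,\Z)$. By the same method we construct, for every $n\geq4$, a cusped strictly convex projective $n$-manifold of finite volume whose fundamental group is not a hyperbolic lattice and whose universal cover is not quasi-isometric to hyperbolic space. This answers a question of Marquis.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we give a new construction of strictly convex projective manifolds of finite volume, which works in all dimensions. Their universal covers approximate every convex body. We then use the construction to find cusped examples that are not hyperbolic, even up to quasi-isometry.

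A domain $\Omega\subset\R P^n$ is \emph{properly convex} if it is convex and bounded in some affine chart, and \emph{strictly convex} if in addition $\partial\Omega$ contains no segment. It carries the Hilbert metric and an associated volume, both invariant under the projective automorphisms of $\Omega$. The domain is \emph{divisible} if a discrete group of automorphisms acts on it cocompactly.

The ergodic theory of finite volume quotients of strictly convex domains is by now well developed. For instance, Bray and Tiozzo \cite{BT} prove a global shadow lemma and a logarithm law for cusp excursions. The supply of examples in high dimension is much thinner. The standard non-compact ones are obtained by bending hyperbolic manifolds along hypersurfaces \cite{Mar12,BM}, and the basic closed ones by bending hyperbolic or Gromov--Thurston manifolds \cite{JM,Kap}. One would like to know which convex domains can occur, and which manifolds.

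Our first result says that, up to an arbitrarily small error, every domain occurs.

\begin{theorem}[Density]\label{T:density}
Let $n\geq2$ and let $D\subset\R P^n$ be any properly convex domain. Every neighborhood of $D$ in the Hausdorff topology contains
\begin{enumerate}
\item a strictly convex divisible domain;
\item a strictly convex domain which is not divisible, and which has a non-compact finite volume quotient by a torsion-free subgroup of $\SL(n+1,\Z)$.
\end{enumerate}
\end{theorem}

As for the manifolds, Benoist \cite{Ben06} for $n=4$ and Kapovich \cite{Kap} for all $n\geq4$ found closed strictly convex projective manifolds with no hyperbolic structure. Marquis \cite[Open question 1]{Mar14} asked whether, in every dimension $n\geq4$, some strictly convex domain has a finite volume quotient but is neither divisible nor quasi-isometric to $\HH^n$. Bray and Tiozzo \cite[Section 7.2]{BT} also raise the possibility of non-compact examples with no hyperbolic metric. We settle both questions.

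\begin{theorem}\label{T:exotic}
For every $n\geq4$ there is a non-compact strictly convex projective $n$-manifold $\Omega/\Gamma$ of finite volume such that
\begin{enumerate}
\item no finite index subgroup of $\Gamma$ is isomorphic to a lattice in $\Isom(\HH^n)$;
\item $\Omega$, with its Hilbert metric, is not quasi-isometric to $\HH^n$;
\item $\Omega$ is not divisible.
\end{enumerate}
\end{theorem}

\subsection{Bending along an arbitrary arrangement}

Both results come from one general theorem. Let $V=\R^{n+1}$, and call a quadratic form on $V$ \emph{Lorentzian} if it has signature $(n,1)$. Let $K$ be $\Q$ or $\Q(\sqrt2)$, with ring of integers $\cO$. A form or covector is \emph{integral} if its matrix has entries in $\cO$. Conditions on Galois conjugates are to be ignored when $K=\Q$.

\begin{definition}
A \emph{seed} consists of an integral Lorentzian form $q_\emptyset$ with positive definite Galois conjugate, nonzero integral covectors $\ell_1,\dots,\ell_m$, and weights $t_1,\dots,t_m\in\{0,1\}$. Put
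\[
Q_0=q_\emptyset+\sum_{i=1}^m t_i\max(\ell_i,0)^2 .
\]
The \emph{seed cone} $\cC_0$ is the subset of one component of $\{q_\emptyset<0\}$ on which $Q_0<0$. We assume that it is nonempty, and denote its projectivization by $\Omega_0$.
\end{definition}

No condition is imposed on the way the hyperplanes $\ker\ell_i$ cross. The covectors of weight $0$ only serve to mark hyperplanes, and are needed for Theorem \ref{T:exotic}.

\begin{theorem}\label{T:general}
Let $n\geq2$ and fix a seed. For every large integer $N$ there are a properly convex domain $\Omega_N$ and a torsion-free group $\Gamma_N<\SL(n+1,\cO)$ acting properly discontinuously on it, such that
\begin{enumerate}
\item $\Omega_N$ is Gromov hyperbolic, hence strictly convex with $C^1$ boundary;
\item $\Omega_N/\Gamma_N$ has finite volume, and is compact if $K=\Q(\sqrt2)$;
\item $\Omega_N\to\Omega_0$ as $N\to\infty$.
\end{enumerate}
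\end{theorem}

Here is the idea. Bending along $\ker\lambda$ replaces a quadratic form $q$ by $q\pm\lambda^2$ on one side of that hyperplane. Bendings along hyperplanes that cross obliquely do not commute, so in general they cannot be performed together on a fixed manifold. Additions of squares do commute. We therefore keep the additions and let the manifold change. We glue pieces of arithmetic hyperbolic manifolds attached to all the forms $q_\emptyset+\sum_{i\in I}t_i\ell_i^2$, and congruence conditions modulo $N$ make the pieces fit. The resulting piecewise hyperbolic metric has cone singularities, but the projective structure has none.

\subsection{Applications}

By Theorem \ref{T:density}, any closed condition satisfied by all strictly convex divisible domains in $\R P^n$ is satisfied by all properly convex domains. For example, in no dimension $n\geq2$ are their hyperbolicity constants bounded. For $n=3$, geometrization shows that every convex body is approximated by the universal covers of convex projective structures on closed hyperbolic $3$-manifolds.

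The theorems of \cite{BT} apply to all our non-compact examples. So the manifolds of Theorem \ref{T:exotic} satisfy the global shadow lemma and the logarithm law, although they are not deformations of hyperbolic manifolds.

\subsection{Historical remarks}

Projective bending is due to Johnson--Millson \cite{JM}, and was carried out for cusped manifolds by Marquis \cite{Mar12} and Ballas--Marquis \cite{BM}. Coxeter polytopes give many further examples in low dimensions; see \cite{Ben06,CLM}. Blayac--Viaggi \cite{BV} use arithmetic pieces to build divisible domains in all dimensions $n\geq3$ that are not strictly convex. We know of no earlier density statement like Theorem \ref{T:density} for $n\geq3$.

The closest earlier work is that of Kapovich \cite{Kap}. He compensates the cone angle of a Gromov--Thurston manifold \cite{GT} by bending along hypersurfaces through its singular locus. The difficulty in the non-compact case is that a finite volume strictly convex manifold has flat cusp cross-sections \cite{CLT15}, and branching along a locus which enters a cusp destroys flatness. By Meyer's theorem, in a non-compact arithmetic manifold every totally geodesic submanifold of dimension at least four does enter a cusp. In our construction the cone angles in each cusp balance automatically.

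Several ingredients are borrowed. Separating hypersurfaces by congruences goes back to Millson \cite{Mil}, and changing the quadratic form across a hypersurface to Gromov--Piatetski-Shapiro \cite{GPS}. Proving convexity by means of a convex function is the method of Koszul \cite{Kos} and Cooper--Long--Tillmann \cite{CLT18}. Deducing hyperbolicity from the strict convexity of limits is an idea of Benoist \cite{Ben03}. Applying Mostow rigidity to hypersurfaces and regluing is an idea of Gromov--Thurston \cite{GT}.

\subsection{Structure of the paper}

Section \ref{S:background} collects the facts on Hilbert geometry that we use. Section \ref{S:cones} gives criteria for convexity and hyperbolicity of a manifold glued from pieces of quadrics. The arithmetic construction and the proof of Theorem \ref{T:general} occupy Section \ref{S:construction}. We prove Theorem \ref{T:density} in Section \ref{S:density} and Theorem \ref{T:exotic} in Section \ref{S:exotic}.

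\section{Hilbert geometry}\label{S:background}

Straight segments are geodesics of the Hilbert metric. In an affine chart, the Hilbert norm of a tangent vector $w$ at $x$ is $\frac12|w|(1/r_++1/r_-)$, where $r_\pm$ are the distances from $x$ to $\partial\Omega$ in the directions $\pm w$. We use the following known facts.

\begin{enumerate}
\item[(H1)] If the straight triangles in $\Omega$ are uniformly thin, then $\Omega$ is Gromov hyperbolic \cite[Section 2]{Zim}. A Gromov hyperbolic $\Omega$ is strictly convex with $C^1$ boundary \cite{Ben03,KN}.
\item[(H2)] The $\PGL(n+1,\R)$-orbit of a divisible domain is closed in the space of properly convex domains \cite{Bz}.
\item[(H3)] If $\Omega$ is strictly convex with $C^1$ boundary and $\Omega/\Gamma$ has finite volume, then every point of $\partial\Omega$ is conical or bounded parabolic. The maximal parabolic subgroups are virtually $\Z^{n-1}$ \cite{CLT15,CM}.
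\end{enumerate}

In the situation of (H3), we call $\Gamma$ \emph{hyperbolizable} if some homeomorphism $\partial\Omega\to\partial\HH^n$ conjugates it to a lattice in $\Isom(\HH^n)$.

\begin{lemma}\label{L:hyperbolizable}
Let $n\geq3$, let $\Omega$ be Gromov hyperbolic, and let $\Omega/\Gamma$ have finite volume. Suppose that $\Omega$ is quasi-isometric to $\HH^n$, or that a finite index subgroup of $\Gamma$ is isomorphic to a lattice in $\Isom(\HH^n)$. Then $\Gamma$ is hyperbolizable.
\end{lemma}

\begin{proof}
A quasi-isometry makes $\Gamma$ a uniformly quasiconformal group of $S^{n-1}$, for which all but countably many points are conical. By Tukia's theorem \cite[Theorem G]{Tuk}, such a group is conjugate to a M\"obius group. That group is geometrically finite with full limit set, so it is a lattice.

In the second case we may assume the subgroup is normal. The isomorphism preserves maximal parabolic subgroups, since on both sides these are the maximal virtually abelian subgroups of rank $n-1$. Hence it is induced by a homeomorphism $h$ of the boundaries \cite{Bow}. For $\gamma\in\Gamma$, the homeomorphism $h\gamma h^{-1}$ normalizes a lattice, so it is M\"obius by Mostow--Prasad rigidity \cite{Pra}.
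\end{proof}

\section{Piecewise quadric cones}\label{S:cones}

Let $e_0=(1,0,\dots,0)$ and $q_{\rm std}=-x_0^2+x_1^2+\dots+x_n^2$.

\begin{definition}
A \emph{piecewise quadric cone} is a connected Hausdorff manifold $X$ with
\begin{itemize}
\item a local homeomorphism $\dev:X\to V$;
\item an action of $\R_{>0}$ lifting multiplication by scalars;
\item a negative $C^1$ function $Q$, homogeneous of degree two.
\end{itemize}
We require that near each point $x$, finitely many hyperplanes through $\dev(x)$ cut $X$ into sectors on each of which $Q$ is a Lorentzian form. These are the \emph{forms at} $x$.
\end{definition}

The forms define a piecewise hyperbolic metric on $X/\R_{>0}$. Put $u=\sqrt{-Q}$. This function is $C^1$ and concave on each sector, so it is concave along every segment in $X$.

A \emph{normalization} at $x$ is a map $g\in\GL(V)$ which sends $\dev(x)$ to $e_0$ and one of the forms at $x$ to a multiple of $q_{\rm std}$. A convex set containing $e_0$ \emph{lifts} if $g\circ\dev$ has a continuous section over it sending $e_0$ to $x$. We say that $X$ \emph{has radius} $r$ if the Euclidean ball of radius $r$ about $e_0$ lifts for all $x$ and $g$.

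\subsection{Convexity}

\begin{proposition}\label{P:convex}
If $X$ has radius $r>0$, then $\dev$ is a homeomorphism onto the cone over a properly convex domain. The Hilbert norm of this domain is at most $r^{-1}$ times the piecewise hyperbolic norm.
\end{proposition}

\begin{proof}
Let $c:[0,T)\to X$ be a segment with constant velocity $w$, where $T<\infty$, and suppose it does not extend to time $T$. We claim that $u(c(t))\to0$.

The function $f=-\log u\circ c$ is $C^1$ and piecewise smooth. The Hessian of $-\frac12\log(-q_{\rm std})$ at $e_0$ is the identity. So, except at isolated times, $f''(t)=|g_tw|^2$ for a suitable normalization $g_t$ at $c(t)$. Since $c$ does not extend, $(T-t)|g_tw|\geq r$. Thus $f''(t)\geq r^2(T-t)^{-2}$, and integrating twice proves the claim.

Fix $x\in X$ and put $v=\dev(x)$. Let $U$ be the set of $y\in V$ such that $[v,y]$ lifts starting from $x$. It is open and star-shaped, and the lifts define a section $\sigma:U\to X$.

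Let $y,z\in U$, and let $\Delta_s$ be the triangle $vyz$ scaled by $s\in(0,1]$ about $v$. Whenever $\Delta_s\subset U$, concavity bounds $u\circ\sigma$ below on $\Delta_s$ by the least of its values at $v,y,z$. By the claim, the set of such $s$ is closed. It is also open and nonempty. Hence $U$ is convex.

The concave function $u\circ\sigma$ has radial limit $0$ at every point of $\partial U$, so it tends to $0$ there. As $u>0$ on $X$ and $X$ is Hausdorff, the open set $\sigma(U)$ is closed. So $\sigma(U)=X$.

The cone $U$ contains no line. Indeed, $u$ would be constant on it, whereas $-\log u$ is strictly convex. Finally, after normalization at any point the domain contains the ball of radius $r$ in the chart $x_0=1$. This gives the bound on the Hilbert norm.
\end{proof}

\subsection{Limits and hyperbolicity}

\begin{definition}
Let $g_k$ be normalizations at points $x_k$ of piecewise quadric cones $X_k$. Let $\cC\ni e_0$ be the cone over a properly convex domain. We say that $(X_k,x_k,g_k)$ \emph{converges} to $\cC$ if there is a continuous function $u_\infty>0$ on $\cC$, tending to $0$ at $\partial\cC$, with the following property. Every compact convex subset of $\cC$ containing $e_0$ lifts for large $k$, and $u_k/u_k(x_k)\to u_\infty$ uniformly on it.
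\end{definition}

\begin{lemma}\label{L:hausdorff}
If in addition each $X_k$ is the cone over a properly convex domain $\Omega_k$, then $g_k\Omega_k$ converges to the projectivization of $\cC$ in the Hausdorff topology.
\end{lemma}

\begin{proof}
Compact subsets of $\cC$ eventually lie in $g_kX_k$. Suppose that points $w_k\in g_kX_k$ accumulate at some $w\notin\overline{\cC}$. By concavity, $u_k/u_k(x_k)\geq1-s$ at $e_0+s(w_k-e_0)$. The segment $[e_0,w]$ leaves $\cC$ at some $s<1$, and $u_\infty$ tends to $0$ there. This is a contradiction.
\end{proof}

\begin{proposition}\label{P:hyperbolic}
Let $X_N$ be piecewise quadric cones, indexed by large integers $N$. Suppose that every sequence $(X_{N_k},x_k,g_k)$ with $N_k\to\infty$ has a subsequence converging to the cone over a strictly convex domain. Then for large $N$, the cone $X_N$ has positive radius and is the cone over a Gromov hyperbolic domain.
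\end{proposition}

\begin{proof}
Suppose that $N_k\to\infty$ and that $X_{N_k}$ does not have radius $1/k$. The points witnessing this have no convergent subsequence, contrary to assumption. So Proposition \ref{P:convex} applies for large $N$, and gives domains $\Omega_N$.

Suppose that $\Omega_{N_k}$ is not hyperbolic, with $N_k\to\infty$. By (H1), it contains a straight triangle $a_kb_kc_k$ and a point $x_k\in[a_k,b_k]$ at distance at least $k$ from the other two sides. Normalize at $x_k$ and pass to a subsequence. By Lemma \ref{L:hausdorff}, the domains converge to a strictly convex domain $\Omega_\infty$. The vertices converge to points $a,b,c$ such that $[a,b]$ meets $\Omega_\infty$, while $[a,c]$ and $[b,c]$ lie in $\partial\Omega_\infty$. Then $a\neq b$, so one of these two boundary segments is nondegenerate. This contradicts strict convexity.
\end{proof}

\section{The arithmetic construction}\label{S:construction}

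Fix a seed. For $I\subset\{1,\dots,m\}$ put
\[
q_I=q_\emptyset+\sum_{i\in I}t_i\ell_i^2 .
\]
For a form $q$, let $q^\sharp$ be the bilinear form on covectors given by its adjugate matrix. When $q$ is nondegenerate, $q^\sharp/\det q$ is the dual form, and Gram matrices of covectors refer to it. All congruences are modulo $N$. Constants may depend on the seed but not on $N$.

\subsection{States and walls}

\begin{definition}
A \emph{state} is a pair $(I,q)$, where $q$ is an integral Lorentzian form with positive definite conjugate, and
\[
q\equiv q_I,\qquad \det q=\det q_I .
\]
A \emph{wall of class} $i$ of this state is an integral covector $\lambda$ such that
\[
\lambda\equiv\ell_i,\qquad q^\sharp(\lambda,\lambda)=q_I^\sharp(\ell_i,\ell_i),
\]
and such that $\ker\lambda$ meets $\{q<0\}$. A wall \emph{passes through} $v$ if $\lambda(v)=0$.
\end{definition}

For a state, $q_I$ is Lorentzian, because $q_I\geq q_\emptyset$ and $\det q_I<0$.

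The \emph{flip} of a pair $(I,q)$ along a covector $\lambda\equiv\ell_i$ of class $i$ is
\[
(I\cup\{i\},\,q+t_i\lambda^2)\quad\text{if } i\notin I,\qquad\qquad (I\smallsetminus\{i\},\,q-t_i\lambda^2)\quad\text{if } i\in I .
\]
Each flip is an involution and preserves the congruence $q\equiv q_I$. Flips of distinct classes commute.

A \emph{frame} is a basis of $V$ of determinant $\pm1$, together with a second such basis if $K\neq\Q$. The \emph{size} of an integral form or covector is the largest modulus among its coefficients in the first basis and those of its conjugate in the second. Given a state $(I,q)$ and $v$ with $q(v)<0$, a frame is \emph{adapted} if $v$ is a positive multiple of the first basis vector, $q$ is a multiple of $q_{\rm std}$, and the conjugate of $q$ is a multiple of the Euclidean form. In an adapted frame $q$ has bounded size.

The dual of a Lorentzian form is positive definite on the covectors that vanish at a negative vector. Since $\det q$ takes finitely many values on states, compactness gives the following.
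\begin{equation}\label{E:bounded}
\parbox{0.85\textwidth}{If a state has size at most $R$ in some frame, and if $|v|\leq R$ and $q(v)\leq-1/R$ in that frame, then its walls through $v$ have size bounded in terms of $R$.}
\end{equation}
In particular, the walls of a state are locally finite in $\{q<0\}$.

\begin{lemma}\label{L:invariants}
For every $R$, the following hold in any frame once $N$ is large enough.
\begin{enumerate}
\item If $q\equiv q_I$, $\lambda\equiv\ell_i$ and $\lambda'\equiv\ell_j$ are integral of size at most $R$, then
\[
\det q=\det q_I\qquad\text{and}\qquad q^\sharp(\lambda,\lambda')=q_I^\sharp(\ell_i,\ell_j).
\]
\item Let $(I,q)$ be a state and let $\lambda_i\equiv\ell_i$, $i\in J$, be integral, all of size at most $R$. Then
\[
q^-=q-\sum_{i\in I\cap J}t_i\lambda_i^2
\]
is Lorentzian, with positive definite conjugate and determinant $\det q_{I\smallsetminus J}$.
\end{enumerate}
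\end{lemma}

\begin{proof}
The quantities in (1) are unchanged by a change of basis of determinant $\pm1$. So they and their conjugates are bounded in terms of $R$. The two sides of each equation differ by an element of $N\cO$, which must vanish for large $N$.

For (2), the polynomial $s\mapsto\det(q-s\sum t_i\lambda_i^2)$ depends only on $\det q$ and the Gram matrix of the $\lambda_i$. By (1) it equals $\det(q_I-s\sum t_i\ell_i^2)$. For $0\leq s\leq1$ the latter forms lie between the Lorentzian forms $q_\emptyset$ and $q_I$, so they are Lorentzian. Hence the signature of $q-s\sum t_i\lambda_i^2$ is constant on $[0,1]$. The same argument applies to the conjugates.
\end{proof}

\begin{lemma}\label{L:local}
Let $N$ be large, let $(I,q)$ be a state, and let $q(v)<0$. The walls through $v$ have distinct classes. The flip of $(I,q)$ along any set of them is a state, and it has the same walls through $v$.
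\end{lemma}

\begin{proof}
Work in an adapted frame. By \eqref{E:bounded}, the walls through $v$ have bounded size. If $\lambda$ and $\lambda'$ have the same class, then $\lambda-\lambda'$ is isotropic by Lemma \ref{L:invariants}(1). It vanishes at $v$, so it is zero.

Let $(I',q')$ be a flip. It has bounded size, so $\det q'=\det q_{I'}$. It is the sum of the form $q^-$ of Lemma \ref{L:invariants}(2) and some squares, and $q'(v)=q(v)<0$. So $q'$ is Lorentzian with positive definite conjugate, and $(I',q')$ is a state. The walls of either state through $v$ have bounded size by \eqref{E:bounded}. By Lemma \ref{L:invariants}(1), they are walls of the other state as well.
\end{proof}

\subsection{Gluing}

Let $(I,q)$ be a state with $q(v)<0$. Its walls through $v$ cut $V$ into open sectors. Assign $(I,q)$ to one sector $S$. To each other sector, assign the flip of $(I,q)$ along the walls separating it from $S$. We call such an assignment a \emph{germ} at $v$. By Lemma \ref{L:local}, a germ is determined by its value on any one sector.

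The walls of the finitely many states in a germ are locally finite. So a germ at $v$ induces a germ at each nearby point $v'$, whose walls are the walls through $v$ that contain $v'$. These families of germs form a basis for a topology on the set $\cX_N$ of all germs. The map $\dev$ that sends a germ to its base point is a local homeomorphism.

If two germs at $v$ induce the same germ at points arbitrarily close to $v$, then they agree on a sector, so they are equal. Thus $\cX_N$ is Hausdorff. The value $Q=q(v)$ does not depend on the sector. The function $Q$ is $C^1$, because $q\pm\lambda^2$ agrees with $q$ to first order along $\ker\lambda$. Hence every component of $\cX_N$ is a piecewise quadric cone.

For $v\in\cC_0$ off the hyperplanes $\ker\ell_i$, put $I(v)=\{i:\ell_i(v)>0\}$. Then $(I(v),q_{I(v)})$ is a state, and $q_{I(v)}(v)=Q_0(v)$. Fix one such point $v_0$. For large $N$ no wall of its state passes through it, so it defines a germ. Let $X_N$ be the component of $\cX_N$ containing this germ.

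\subsection{Limits}

The next proposition is the main step. Its second case describes what one sees from deep inside a cusp.

\begin{proposition}\label{P:limits}
Let $N_k\to\infty$, and let $g_k$ be normalizations at points $x_k\in\cX_{N_k}$. Then a subsequence converges to the cone over a strictly convex domain.
\end{proposition}

\begin{proof}
Let $(I,q_k)$ be the state used in the normalization; we may assume that $I$ is constant. After rescaling $x_k$, we work in the adapted frame given by $g_k$, so that $\dev(x_k)=e_0$. A \emph{bounded sequence of class} $i$ is a sequence of integral covectors $\lambda_k\equiv\ell_i$ modulo $N_k$ of bounded size.

Passing to a subsequence, we find a set $J$ of classes with the following two properties. Each $i\in J$ has a convergent bounded sequence $\lambda_{i,k}$. No other class has a bounded sequence along any subsequence. Let $q_k^-$ be the Lorentzian form that Lemma \ref{L:invariants}(2) attaches to $q_k$ and the $\lambda_{i,k}$. After a further extraction, one of two cases occurs. In each we define a family $\cH_k$ of covectors and an open set $U\subset V$.

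\smallskip
\textbf{Case 1}: \emph{every bounded sequence of class $i$, along any subsequence, eventually equals $\lambda_{i,k}$.} Put $\cH_k=\{\lambda_{i,k}:i\in J\}$ and $U=V$.

\smallskip
\textbf{Case 2}: \emph{some class has two bounded sequences that differ for all $k$.} By Lemma \ref{L:invariants}(1), the difference of two bounded sequences of the same class is eventually orthogonal to every bounded sequence. So these differences are isotropic and mutually orthogonal, hence proportional. This forces $K=\Q$, since otherwise the conjugate form is definite.

Let $\delta_k$ be $N_k$ times the primitive integral covector in this common direction, with $\delta_k(e_0)>0$. It has bounded size. Put
\[
\cH_k=\{\lambda_{i,k}+j\delta_k:\ i\in J,\ j\in\Z\}.
\]
Compose $g_k$ with rotations about $e_0$, which we may assume converge. We then have coordinates $(s,y,h)\in\R\times\R^{n-1}\times\R$ in which $e_0=(1,0,\frac12)$, the covector $\delta_k$ is a multiple of $s$, and $q_k$ is a fixed multiple of $|y|^2-2sh$. We suppress this multiple. The members of $\cH_k$ are orthogonal to $\delta_k$, so they do not involve $h$. Put $U=\{s>0\}$.

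\smallskip
In both cases, every bounded sequence eventually lies in $\cH_k$. The kernels of the members of $\cH_k$ are locally finite in $U$, and those of one class are disjoint in $U$. Start from a point close to $e_0$ in the sector of $(I,q_k)$, move along a segment to a generic $v\in U$, and flip along each member of $\cH_k$ that is crossed. This defines a pair $(I_{k,v},q_{k,v})$, and crossing one kernel changes it by the corresponding flip. The function $Q_k(v)=q_{k,v}(v)$ extends to a $C^1$ function on $U$.

In Case 1 we have, for suitable signs,
\[
Q_k=q_k^-+\sum_{i\in J}t_i\max(\pm\lambda_{i,k},0)^2 .
\]
Along a subsequence, $Q_k$ converges in $C^1$ on compact sets to a function $Q_\infty$ of the same kind. The limit $q^-$ of $q_k^-$ is Lorentzian, since the determinant is constant. Let $\cC$ be the subset where $Q_\infty<0$ of the component of $\{q^-<0\}$ that contains $e_0$. In an affine chart where $q^-=|y|^2-1$, the function $Q_\infty$ is strictly convex and proper. So $\cC$ is the cone over a strictly convex domain.

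In Case 2, on the chart $s=1$ we have $Q_k=f_k(y)-2h$. The function $f_k$ is $C^1$ and piecewise quadratic, and it vanishes to first order at $0$. On each piece, its quadratic part is the restriction of $q_k^-$ to the $y$-space plus at most $m$ bounded squares. This restriction is positive definite because $q_k^-$ is Lorentzian. It is bounded and has constant determinant. Hence the Hessians of the $f_k$ lie between two fixed positive multiples of the identity. Along a subsequence, $f_k$ converges to a strictly convex function $f\geq0$ of quadratic growth. Let $\cC$ be the cone over $\{2h>f(y)\}$, and let $Q_\infty$ be the limit of $Q_k$. The projective boundary of this domain is the graph of $f/2$ together with one point, so it contains no segment.

In both cases $\sqrt{-Q_\infty}$ tends to $0$ at $\partial\cC$. It remains to lift a compact convex neighborhood $B\subset\cC$ of $e_0$.

For generic $v\in B$, the forms $q_{k,v}$ have uniformly bounded size. This is clear in Case 1. In Case 2 it holds because $q_{k,v}$ is determined by the second order Taylor polynomial of $f_k$ at a point of a fixed compact set. For large $k$, these forms are uniformly negative at $v$, and they are Lorentzian with positive definite conjugate by the descriptions above. So $(I_{k,v},q_{k,v})$ is a state by Lemma \ref{L:invariants}(1).

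Consider such a state and a point of $B$ in the closure of its region. By \eqref{E:bounded}, its walls through that point have bounded size, so they belong to $\cH_k$ for large $k$. Conversely, the members of $\cH_k$ that vanish somewhere on $B$ have bounded size. So those through the point are walls, by Lemma \ref{L:invariants}(1). Therefore the states $(I_{k,v},q_{k,v})$ define a germ at each point of $B$. This is a section through $x_k$, along which $Q=Q_k$.
\end{proof}

For the base point $v_0$ the frame does not depend on $k$, so a bounded sequence of class $i$ eventually equals $\ell_i$. We are then in Case 1 with $Q_k=Q_0$, and we obtain:
\begin{equation}\label{E:seed}
\parbox{0.85\textwidth}{Each compact convex subset of $\cC_0$ containing $v_0$ lifts to $X_N$ for large $N$. On it, the only walls are the $\ell_i$ and the states are $(I(v),q_{I(v)})$.}
\end{equation}

\subsection{Proof of Theorem \ref{T:general}}

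By Propositions \ref{P:limits} and \ref{P:hyperbolic}, for large $N$ the map $\dev$ identifies $X_N$ with the cone over a Gromov hyperbolic domain $\Omega_N$. By \eqref{E:seed} and Lemma \ref{L:hausdorff}, $\Omega_N\to\Omega_0$.

Let $\Gamma(N)$ be the principal congruence subgroup of level $N$ in $\SL(n+1,\cO)$. It is torsion-free, and it acts on states, on walls and on $\cX_N$. Let $\Gamma_N$ be the stabilizer of $X_N$.

A \emph{cell} of a state $(I,q)$ is the closure in $\{q<0\}$ of a component of the complement of its walls. Each cell embeds in $\cX_N$. The cells of all states form a locally finite tiling of $\cX_N$.

We use two theorems of Borel and Harish-Chandra \cite{BHC}, after restriction of scalars if $K\neq\Q$. First, the integral points on a closed orbit of a reductive $\Q$-group form finitely many orbits under any arithmetic subgroup. The forms of a given nonzero determinant make up a closed orbit of $\SL_{n+1}$, so there are finitely many $\Gamma(N)$-orbits of states. Second, the stabilizer of a state $(I,q)$ in $\Gamma(N)$ is a lattice in $\SO(q)$. It is cocompact if $K=\Q(\sqrt2)$, because $q$ is then anisotropic.

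It follows that $\Gamma(N)$ acts properly discontinuously on $\cX_N/\R_{>0}$. The quotient is obtained by cutting finitely many finite volume hyperbolic manifolds along hypersurfaces and regluing the pieces. It is compact if $K=\Q(\sqrt2)$. One of its components is $\Omega_N/\Gamma_N$. This has finite piecewise hyperbolic volume, and hence finite Hilbert volume by Proposition \ref{P:convex}. \qed

\medskip
The same argument applies to intersections of walls.

\begin{lemma}\label{L:strata}
Let $n\geq4$ and $d\in\{1,2\}$. Let $\mu_1,\dots,\mu_d$ be linearly independent walls through a point of $X_N$, and let $E$ be the intersection of $\Omega_N$ with their kernels. Then they are walls at every point of $E$. The subgroup $\Gamma_E<\Gamma_N$ fixing these covectors acts on $E$ with a quotient of finite piecewise hyperbolic volume.
\end{lemma}

\begin{proof}
By the local description of $\cX_N$, the set of points of $E$ at which they are walls is open and closed. Consider all tuples $(I,q,\mu_1',\dots,\mu_d')$ consisting of a state and independent walls of the same classes through a common negative vector. By Lemma \ref{L:invariants}, $I$ determines $\det q$ and the Gram matrix, which is nondegenerate. By Witt's theorem these conditions define a closed orbit of $\SL_{n+1}$. So the tuples form finitely many $\Gamma(N)$-orbits, and their stabilizers are lattices in $\SO(n-d,1)$. The space $E/\Gamma_E$ is assembled from pieces of the corresponding finitely many hyperbolic manifolds, each piece being used a bounded number of times.
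\end{proof}

\section{Proof of the density theorem}\label{S:density}

We first show how to produce cusps.

\begin{lemma}\label{L:cusp}
Let $K=\Q$, let $v\in\cC_0$ lie off the hyperplanes $\ker\ell_i$, and put $I=I(v)$. Let $p\in\Z^{n+1}$ be a nonzero $q_I$-isotropic vector in $\overline{\cC_0}$ with $\ell_i(p)\ell_i(v)>0$ for all $i$. Then for large $N$, the ray from $v$ to $p$ and some $q_I$-horoball centered at $p$ lie in the interior of a single cell of $X_N$. Consequently $\Omega_N/\Gamma_N$ is not compact, and $\Omega_N$ is not divisible unless it is an ellipsoid.
\end{lemma}

\begin{proof}
A wall $\lambda$ of $(I,q_I)$ of class $i$ has $\lambda(p)\equiv\ell_i(p)\not\equiv0$, so $|\lambda(p)|\geq1$. If it passes through a point $w$ with $q_I(w)=-1$, then $|\lambda(p)|\leq C|q_I(w,p)|$, with $C$ independent of $N$. So no wall meets the horoball $|q_I(w,p)|<1/C$. The part of the ray outside this horoball is compact. By \eqref{E:seed}, it lifts to $X_N$ and meets no wall when $N$ is large.

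A nontrivial unipotent element of $\Gamma(N)\cap\SO(q_I)$ fixing $p$ preserves the horoball, so it lies in $\Gamma_N$. Its displacement tends to $0$ along the ray in the hyperbolic metric, hence also in the Hilbert metric. So the quotient is not compact.

Normalized at points going out along the ray, $X_N$ converges to the cone over an ellipsoid. By Lemma \ref{L:hausdorff}, the orbit closure of $\Omega_N$ contains an ellipsoid. The last assertion follows from (H2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:density}]
Ellipsoids form a closed set with empty interior in the space of properly convex domains. So we may assume that the given neighborhood of $D$ contains no ellipsoid.

Work in a rational affine chart in which $D$ is bounded. Choose a polytope $\Pi=\{\ell_1\leq0,\dots,\ell_m\leq0\}$ close to $D$, with $\ell_i\in\Z^{n+1}$ and with $\overline D$ in its interior. Take an ellipsoid containing $D$ whose boundary meets $\overline D$. Enlarge it slightly to an ellipsoid $\mathcal E=\{q_\emptyset<0\}$, where $q_\emptyset$ is integral and equivalent over $\Q$ to
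\[
-ax_0^2+x_1^2+\dots+x_n^2 .
\]
Here $a=\sqrt2$ for part (1) and $a=1$ for part (2). We may arrange that $\partial\mathcal E$ still meets the interior of $\Pi$.

For a positive integer $T$, consider the seed given by $q_\emptyset$ and the covectors $T\ell_i$, all of weight $1$. As $T\to\infty$, its domain decreases to $\mathcal E\cap\Pi$, which lies between $D$ and $\Pi$. Fix $T$ so large that the seed domain lies in the given neighborhood. By Theorem \ref{T:general}, so does $\Omega_N$ for large $N$. This proves (1).

In case (2), rational points are dense in $\partial\mathcal E$, so one of them lies in the interior of $\Pi$. Lemma \ref{L:cusp} applies to it with $I=\emptyset$, and completes the proof.
\end{proof}

\section{Non-hyperbolic manifolds with cusps}\label{S:exotic}

Let $n\geq4$ and $K=\Q$. We bend along two hyperplanes that cross obliquely, which creates a cone angle different from $2\pi$. We surround their intersection by eight marked hyperplanes, and double along each of these in turn. If all the resulting manifolds were hyperbolic, Mostow rigidity would force the cone angle to be a multiple of $2\pi$. So the example in Theorem \ref{T:exotic} is one of a finite list; we do not determine which.

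\subsection{The seed}

For a small rational $c>0$, put
\[
q_\emptyset=-x_0^2+x_1^2+2cx_1x_2+x_2^2+x_3^2+\dots+x_n^2,\qquad \ell_1=x_1,\qquad \ell_2=x_2,
\]
where $\ell_1$ and $\ell_2$ have weight $1$. Let $a_+=2$ and $a_-=1$. For $\varepsilon=\pm$ and $\eta\in\{0,\frac18\}$, add the following covectors, of weight $0$:
\[
\mu^1_{\varepsilon,\eta}=\varepsilon\Big(x_1+\frac{c}{a_\varepsilon}x_2\Big)-\frac{x_0}4+\eta x_3,
\qquad
\mu^2_{\varepsilon,\eta}=\varepsilon\Big(x_2+\frac{c}{a_\varepsilon}x_1\Big)-\frac{x_0}4+\eta x_3 .
\]
Multiplying all covectors by a suitable integer and $q_\emptyset$ by its square makes the seed integral. We suppress this factor. The seed cone is the one containing $e_0$.

On the quadrant $S=\{\varepsilon_1x_1>0,\ \varepsilon_2x_2>0\}$, the function $Q_0$ is a form $q_S$ in which $x_1^2$ and $x_2^2$ have coefficients $a_{\varepsilon_1}$ and $a_{\varepsilon_2}$. For small $c$ the following hold, together with the statements obtained by exchanging the indices $1$ and $2$.

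\begin{enumerate}
\item[(S1)] The form $q_\emptyset$ is positive definite on $\ker\ell_1\cap\ker\mu^1_{\varepsilon,\eta}$. Hence the Gram matrix of these two covectors is indefinite for every $q_I$, and $\ker\mu^1_{\varepsilon,\eta}$ meets $\cC_0$ only where $\varepsilon x_1>0$.
\item[(S2)] If $x_1^2$ has coefficient $a_\varepsilon$ in $q_I$, then $q_I^\sharp(\ell_2,\mu^1_{\varepsilon,\eta})=0$.
\item[(S3)] For each quadrant $S$, the four covectors $\mu^1_{\varepsilon_1,\eta}$, $\mu^2_{\varepsilon_2,\eta}$ vanish at a common point $v_S\in S\cap\cC_0$. Any three of them are linearly independent.
\item[(S4)] The sum of the dihedral angles of the four quadrants, each measured with its form $q_S$, is not a multiple of $2\pi$.
\end{enumerate}

Indeed, (S1) and (S3) are checked at $c=0$, where $v_S=(1,\frac{\varepsilon_1}4,\frac{\varepsilon_2}4,0,\dots,0)$, and they persist for small $c$. For (S2), the vector dual to $\ell_2$ is proportional to $(0,-c,a_\varepsilon,0,\dots,0)$. For (S4), the sum is
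\[
\arccos\frac c2+\arccos c+2\arccos\Big(\!-\frac c{\sqrt2}\Big)=2\pi-\Big(1-\frac1{\sqrt2}\Big)^2c+O(c^3).
\]
Fix such a $c$. Write $\Omega=\Omega_N$ and $\Gamma=\Gamma_N$, with $N$ large. For each of the eight marked covectors $\mu$, we call $H=\Omega\cap\ker\mu$ a \emph{mirror}. By \eqref{E:seed} and Lemma \ref{L:strata}, $\mu$ is a wall at every point of $H$.

\begin{lemma}\label{L:mirror}
The $\Gamma$-translates of a mirror $H$ are locally finite, and distinct translates are disjoint. The stabilizer $\Gamma_H$ preserves each side of $H$. With its piecewise hyperbolic metric, $H$ is isometric to $\HH^{n-1}$, and $\Gamma_H$ acts on it as a lattice. There is a linear reflection $r_H$ in $\ker\mu$ which preserves $Q$ near the cone over $H$.
\end{lemma}

\begin{proof}
The translates of $\mu$ are walls of one class, so the first two assertions follow from Lemma \ref{L:local}.

Say $\mu=\mu^1_{\varepsilon,\eta}$. Two walls through a negative vector have a positive semidefinite Gram matrix, and by Lemma \ref{L:invariants} it equals the corresponding matrix for the seed. By (S1), no wall of class $1$ meets $H$. So whether $1\in I$ does not change along $H$. By (S2), every wall of class $2$ meeting $H$ is then orthogonal to $\mu$.

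Flipping along such a wall does not change the vector dual to $\mu$. So all forms at points of $H$ determine the same reflection $r_H$. It preserves these forms and the walls of class $2$ meeting $H$, hence it preserves $Q$ near the cone over $H$.

Inside $H$, the form changes only across the walls of class $2$, and these are disjoint. So the metric on $H$ is locally hyperbolic. It dominates a multiple of the Hilbert metric, so it is complete. As $H$ is simply connected, it is isometric to $\HH^{n-1}$. The quotient has finite volume by Lemma \ref{L:strata}.
\end{proof}

\subsection{Doubling}

Fix a mirror $H$ and one of its sides. Let $P$ be the closure in $\Omega$ of the component of $\Omega\smallsetminus\Gamma H$ adjacent to $H$ on that side, and let $\Gamma_P$ be its stabilizer. The \emph{faces} of $P$ are the translates of $H$ that bound it.

Let $W$ be the free product of groups of order two, one for each face. It acts on $V$ through the reflections of Lemma \ref{L:mirror}. Glue copies of the cone over $P$, indexed by $W$, along their faces. By Lemma \ref{L:mirror}, the result is a piecewise quadric cone $X'_N$. The group $\Gamma'=W\rtimes\Gamma_P$ acts properly discontinuously on $X'_N/\R_{>0}$, with quotient $P/\Gamma_P$.

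\begin{proposition}\label{P:double}
For large $N$, the cone $X'_N$ is the cone over a Gromov hyperbolic domain $\Omega'$. The quotient $\Omega'/\Gamma'$ is non-compact and has finite volume, and $\Omega'$ is not divisible unless it is an ellipsoid. The same holds for $\Omega$ and $\Gamma$.
\end{proposition}

\begin{proof}
We verify the hypothesis of Proposition \ref{P:hyperbolic}. Say $H$ is defined by $\mu=\mu^1_{\varepsilon,\eta}$. Using the action of $W$, it suffices to consider points $x_k$ in the cones over $P_k\subset\Omega_{N_k}$. Apply Proposition \ref{P:limits} to these points, and keep the notation of its proof.

If each compact subset of $\cC$ eventually meets no face of $P_k$, then $X'_{N_k}$ also converges to $\cC$. Otherwise, we pass to a subsequence in which a face meets a fixed compact set. The faces that meet a given compact set are eventually defined by members of $\cH_k$ of the class of $\mu$.

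\smallskip
\textbf{Case 1}. There is only one such member. The faces converge to a hyperplane $L$ meeting $\cC$, and their reflections converge to a reflection $r$ in $L$. Let $\cC^+$ be the intersection of $\cC$ with the closed half-space on the side of the $P_k$. Folding along the face shows that compact subsets of $\cC'=\cC^+\cup r\cC^+$ lift to $X'_{N_k}$. The functions $u_k/u_k(x_k)$ converge to the symmetrization of $u_\infty$, which tends to $0$ at $\partial\cC'$.

It remains to see that $\cC'$ is the cone over a strictly convex domain. Let $p$ be a vector with $rp=-p$. The concave function $u_\infty$ has zero derivative in the direction $p$ at each point of $\cC\cap L$. So it is bounded above on $\cC$ by the linear forms $du_\infty(v)$, $v\in\cC\cap L$, all of which vanish on $p$. It follows that projection onto $L$ along $p$ maps $\cC$ into $\cC\cap L$. A segment from $\cC^+$ to $r\cC^+$ therefore crosses $L$ inside $\cC$, so $\cC'$ is convex. A segment in its projective boundary would have a subsegment in one of the two halves, contradicting the strict convexity of $\cC$.

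\smallskip
\textbf{Case 2}. All members of $\cH_k$ are orthogonal to the isotropic covector $\delta_k$, so their Gram matrices are positive semidefinite. By (S1), $\cH_k$ has no member of class $1$. So whether $1\in I$ is the same at $x_k$ as on the face. By (S2), the members of class $2$ are orthogonal to those of the class of $\mu$.

Hence the reflections in these faces preserve $s$ and $Q_k$, and they act on the $y$-coordinate as Euclidean reflections in parallel hyperplanes. Folding into the slab or half-space that contains $e_0$ does not increase $|y/s|$. So it sends a compact subset of $\cC$ into a compact subset independent of $k$. Thus compact subsets of $\cC$ lift to $X'_{N_k}$ with $Q=Q_k$, and the limit is $\cC$ itself.

\smallskip
Proposition \ref{P:hyperbolic} now gives $\Omega'$. The quotient has finite volume by Proposition \ref{P:convex}, since $P/\Gamma_P$ has finite piecewise hyperbolic volume.

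By Meyer's theorem every $q_I$ is isotropic over $\Q$, so rational points are dense in $\partial\Omega_0$. Choose one on the given side of $\ker\mu$ and off all the hyperplanes of the seed, and apply Lemma \ref{L:cusp} with $v$ close to it. By \eqref{E:seed}, the resulting cell lies in $P$ for large $N$. The proof of Lemma \ref{L:cusp} then gives the remaining assertions, for both $\Omega$ and $\Omega'$.
\end{proof}

\subsection{Proof of Theorem \ref{T:exotic}}

Fix $N$ so large that Proposition \ref{P:double} holds for all eight mirrors and both sides of each. Assume also that \eqref{E:seed} holds for a compact convex set $B$ containing $e_0$ and the four points $v_S$ in its interior.

We show that one of the groups $\Gamma$, $\Gamma'$ is not hyperbolizable. By Lemma \ref{L:hyperbolizable}, its domain is then not quasi-isometric to $\HH^n$, and in particular is not an ellipsoid. By Lemma \ref{L:hyperbolizable} and Proposition \ref{P:double}, any torsion-free subgroup of finite index in that group satisfies the theorem. Such a subgroup exists: take $\Gamma$ itself, or the subgroup of $\Gamma'$ on which the length in $W$ is even.

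Suppose, to the contrary, that all these groups are hyperbolizable. Let $\rho:\Gamma\to\Isom(\HH^n)$ be a lattice embedding.

\smallskip
\textbf{Step 1}: \emph{each mirror $H$ has an isometric embedding $\varphi_H:H\to\HH^n$ which is equivariant for $\rho|_{\Gamma_H}$.}

Consider the chamber $P$ on one side of $H$, and conjugate $\Gamma'$ to a lattice by a homeomorphism $h:\partial\Omega'\to\partial\HH^n$. The reflection in a face $F$ of $P$ fixes exactly the $(n-2)$-sphere $\partial F$ in $\partial\Omega'$. So it becomes the reflection in a hyperplane $F^*\subset\HH^n$.

The discs in $\partial\Omega'$ cut off by distinct faces of $P$ are disjoint. So the hyperplanes $F^*$ bound a convex region $P^*$, which is $\Gamma_P$-invariant and whose $W$-translates have disjoint interiors. Thus $P^*/\Gamma_P$ is a finite volume hyperbolic manifold with totally geodesic boundary. Its boundary components $F^*/\Gamma_F$ have finite volume and dimension $n-1\geq3$. By Lemma \ref{L:mirror} and Mostow--Prasad rigidity, there are $\Gamma_F$-equivariant isometries $F\to F^*$.

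Cutting $\Omega/\Gamma$ along $H/\Gamma_H$ gives one or two pieces $P/\Gamma_P$. Replace each by $P^*/\Gamma_P$, and reglue using these isometries. As in \cite{GPS}, the result is a complete hyperbolic manifold of finite volume. By van Kampen's theorem its fundamental group is $\Gamma$, and it contains $H/\Gamma_H$ as a totally geodesic hypersurface. By Mostow--Prasad rigidity its holonomy is conjugate to $\rho$. This gives $\varphi_H$.

\smallskip
\textbf{Step 2}: \emph{if two mirrors $H,H'$ pass through a point $v_S$, then $\varphi_H=\varphi_{H'}$ on $E=H\cap H'$.}

By the proof of Lemma \ref{L:mirror}, $E$ is orthogonal to every wall of weight $1$ that it meets. So it is a totally geodesic copy of $\HH^{n-2}$ in both mirrors. By Lemma \ref{L:strata}, $\Gamma_E$ acts on it as a lattice. Both embeddings send the attracting fixed point of each loxodromic $\gamma\in\Gamma_E$ to that of $\rho(\gamma)$. These points are dense in $\partial E$, so the embeddings agree.

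\smallskip
\textbf{Step 3}: \emph{extension over the quadrants.}

Fix a quadrant $S$, and let $\mu_1,\dots,\mu_4$ be the marked covectors that vanish at $v_S$. View $\HH^n$ as a hyperboloid in $\R^{n,1}$. On $B\cap\overline S$ the function $Q$ equals $q_S$. So on this set the embedding of the $j$-th mirror is induced by a linear isometric embedding
\[
A_j:(\ker\mu_j,q_S)\to\R^{n,1}.
\]
By Step 2, $A_i=A_j$ on $\ker\mu_i\cap\ker\mu_j$.

By (S3), we can complete $\mu_1,\mu_2,\mu_3$ to a basis of $V^*$. Each vector of the dual basis lies in at least two of the three kernels. So $A_1,A_2,A_3$ have a common linear extension $A_S:V\to\R^{n,1}$. Any two vectors of the dual basis lie in a common kernel, so $A_S$ is an isometry for $q_S$. It also extends $A_4$, because $\ker\mu_4$ is spanned by its intersections with $\ker\mu_1$ and $\ker\mu_2$.

\smallskip
\textbf{Step 4}: \emph{the cone angle.}

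Let $S$ and $S'$ be adjacent quadrants, separated say by $\ker\ell_2$. The two mirrors defined by $\mu^1_{\varepsilon,0}$ and $\mu^1_{\varepsilon,1/8}$ contain both $v_S$ and $v_{S'}$, so they cross $\ker\ell_2$ inside $B$. Hence $A_S$ and $A_{S'}$ agree on the intersections of $\ker\ell_2$ with the two kernels. These intersections span $\ker\ell_2$, so $A_S=A_{S'}$ on $\ker\ell_2$. Moreover, $A_S(S)$ and $A_{S'}(S')$ lie on opposite sides of the image of $\ker\ell_2$, since $\varphi_H$ is an isometric embedding for either of these mirrors.

Thus the four wedges $A_S(S)$ have a common edge, follow one another around it in the same direction, and close up. The sum of their dihedral angles is therefore a multiple of $2\pi$. This contradicts (S4), and completes the proof. \qed

\begin{thebibliography}{CLT18}

\bibitem[BM20]{BM} S. Ballas and L. Marquis, \emph{Properly convex bending of hyperbolic manifolds}, Groups Geom. Dyn. 14 (2020).

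\bibitem[Ben03]{Ben03} Y. Benoist, \emph{Convexes hyperboliques et fonctions quasisym\'etriques}, Publ. Math. IH\'ES 97 (2003).

\bibitem[Ben06]{Ben06} Y. Benoist, \emph{Convexes hyperboliques et quasiisom\'etries}, Geom. Dedicata 122 (2006).

\bibitem[Bz60]{Bz} J.-P. Benz\'ecri, \emph{Sur les vari\'et\'es localement affines et localement projectives}, Bull. Soc. Math. France 88 (1960).

\bibitem[BV23]{BV} P.-L. Blayac and G. Viaggi, \emph{Divisible convex sets with properly embedded cones}, arXiv preprint, 2023.

\bibitem[BHC62]{BHC} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962).

\bibitem[Bow12]{Bow} B. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).

\bibitem[BT21]{BT} H. Bray and G. Tiozzo, \emph{A global shadow lemma and logarithm law for geometrically finite Hilbert geometries}, arXiv preprint, 2021.

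\bibitem[CLM16]{CLM} S. Choi, G.-S. Lee and L. Marquis, \emph{Convex projective generalized Dehn filling}, arXiv:1611.02505.

\bibitem[CLT15]{CLT15} D. Cooper, D. Long and S. Tillmann, \emph{On convex projective manifolds and cusps}, Adv. Math. 277 (2015).

\bibitem[CLT18]{CLT18} D. Cooper, D. Long and S. Tillmann, \emph{Deforming convex projective manifolds}, Geom. Topol. 22 (2018).

\bibitem[CM14]{CM} M. Crampon and L. Marquis, \emph{Finitude g\'eom\'etrique en g\'eom\'etrie de Hilbert}, Ann. Inst. Fourier 64 (2014).

\bibitem[GPS88]{GPS} M. Gromov and I. Piatetski-Shapiro, \emph{Non-arithmetic groups in Lobachevsky spaces}, Publ. Math. IH\'ES 66 (1988).

\bibitem[GT87]{GT} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987).

\bibitem[JM87]{JM} D. Johnson and J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.

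\bibitem[Kap07]{Kap} M. Kapovich, \emph{Convex projective structures on Gromov--Thurston manifolds}, Geom. Topol. 11 (2007).

\bibitem[KN02]{KN} A. Karlsson and G. Noskov, \emph{The Hilbert metric and Gromov hyperbolicity}, Enseign. Math. 48 (2002).

\bibitem[Kos68]{Kos} J.-L. Koszul, \emph{D\'eformations de connexions localement plates}, Ann. Inst. Fourier 18 (1968).

\bibitem[Mar12]{Mar12} L. Marquis, \emph{Exemples de vari\'et\'es projectives strictement convexes de volume fini en dimension quelconque}, Enseign. Math. 58 (2012).

\bibitem[Mar14]{Mar14} L. Marquis, \emph{Around groups in Hilbert geometry}, in Handbook of Hilbert geometry, EMS, 2014; arXiv:1303.7099.

\bibitem[Mil76]{Mil} J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).

\bibitem[Pra73]{Pra} G. Prasad, \emph{Strong rigidity of $\Q$-rank $1$ lattices}, Invent. Math. 21 (1973).

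\bibitem[Tuk86]{Tuk} P. Tukia, \emph{On quasiconformal groups}, J. Analyse Math. 46 (1986).

\bibitem[Zim17]{Zim} A. Zimmer, \emph{Projective Anosov representations, convex cocompact actions, and rigidity}, arXiv:1704.08582.

\end{thebibliography}

\end{document}
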